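# The Kézdy–Snevily conjecture for large even n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for large $n$, given any $n-1$ permutations of $[n]$, some permutation agrees with each of them in at most one position. Hence, for large even $n$, the smallest set of permutations with covering radius at most $n-2$ has exactly $n$ members, as conjectured by Kézdy and Snevily. The previous lower bound was $3n/4$.

## 1. Introduction

Let $f(n,2)$ be the least size of a set of permutations of $[n]$ with Hamming covering radius at most $n-2$. That is, every permutation must agree with some member of the set in at least two positions. Kézdy and Snevily conjectured that $f(n,2)=n$ for even $n$ and $f(n,2)>n$ for odd $n$. Their conjecture implies the conjectures of Ryser and Brualdi on transversals in Latin squares [4].

For even $n$ the $n$ cyclic shifts show that $f(n,2)\le n$. Indeed, if $\pi$ agreed with each shift at most once, the differences $\pi(i)-i$ would be distinct modulo $n$, and would sum to $n/2$ rather than $0$. The other known bounds are:

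- $f(n,2)\ge\lfloor n/2\rfloor+2$, by Cameron and Wanless [4];
- $f(n,2)\le n+O(\log n)$, by Wanless and Zhang [11];
- $f(n,2)>3n/4$, by Hendrey and Wanless [6]. This is the best lower bound I know of.

**Theorem 1.** *For all sufficiently large $n$ and any $n-1$ permutations of $[n]$, some permutation agrees with each of them in at most one position. Consequently*
$$f(n,2)=n\ \text{ for large even } n,\qquad n\le f(n,2)\le n+O(\log n)\ \text{ for large odd } n.$$

For odd $n$ this is one short of the conjectured lower bound. That last step would imply Ryser's conjecture for large orders, and is not proved here. Theorem 1 contains Montgomery's theorem [9] that Brualdi's conjecture holds for large orders: apply it to the symbol permutations of a Latin square of order $n-1$, each extended by a fixed point.

**Method.** Our argument shares a broad outline with, and takes the language of fibres and missing pairs from, Florath's proof that $K_8(4,2)=23$ [5], which also concerns a covering radius two less than the length. He passes to the graphs of pairs *missing* from the code and bounds their degrees by counting fibres. He then shows that the covering property forces a block structure, and refutes that structure.

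Our missing pairs are (position, value) pairs. Their basic count, (1) below, also appears in [6]. When there are many missing pairs, Section 4 forces a block structure and Section 5 refutes it. When there are few, Section 3 reduces the problem to the following theorem, proved in Section 6.

**Theorem 2.** *Let $\varepsilon=10^{-4}$ and let $N$ be large. Let $G$ be a properly edge-coloured bipartite graph with classes $X,Y$ of size $N$ and with $N+\sigma$ colours. Suppose every vertex and every colour is on at least $(1-\varepsilon)N$ edges. Let $X_1\subseteq X$ and $Y_1\subseteq Y$.*

1. *If $\sigma=9$, then $G$ has a rainbow perfect matching.*
2. *If $\sigma=2$ and $|X_1|,|Y_1|\ge N/10$, or if $\sigma=-1$ and $|X_1|+|Y_1|\ge1.1N$, then $G$ has a rainbow matching of size $N-1$ whose two uncovered vertices lie in $X_1$ and $Y_1$.*

The related results of [9] (see also [2]) assume polylogarithmically small degree errors and use 100 spare colours. We need a constant error and control over the uncovered vertices. Our proof borrows Montgomery's architecture of switchers, an identity colour and an addition structure. We find the switchers by an entropy argument in the spirit of [1].

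Besides standard inequalities, we use three published results.

- **(T1)** [7] The edges of a linear 3-uniform hypergraph of maximum degree $\Delta$ can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.
- **(T2)** [8] For every large $h$ there is a bipartite graph of maximum degree at most 100, with classes $[3h]$ and $F_0\sqcup F$ where $|F_0|=|F|=2h$, such that $[3h]$ can be perfectly matched to $F_0\cup F'$ for every $h$-subset $F'\subseteq F$.
- **(T3)** [10] For every $\eta>0$ and all large $r$, a properly edge-coloured bipartite graph with $r$ colours, each on at least $(1+\eta)r$ edges, has a rainbow matching using every colour.

## 2. Fibres and missing pairs

Fix $n-1$ permutations, with repetitions allowed, and call them *colours*. The *fibre* of a cell $(i,j)\in[n]^2$ is the set of colours sending $i$ to $j$. The cell is *blank* (a missing pair), *single* or *multiple* according as its fibre has size $0$, $1$ or more. A *line* is a row or a column.

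A *partial transversal* is a set of blank or single cells, no two sharing a line or a colour. It is a *transversal* if it has $n$ cells. To prove Theorem 1 it suffices to find a transversal.

The $n$ fibres in a line $\ell$ partition the $n-1$ colours. So the number of blank cells in $\ell$ is
$$\beta(\ell)=1+\sum_{e\in\ell\text{ multiple}}\bigl(|\mathrm{fibre}(e)|-1\bigr).\tag{1}$$
Thus $\ell$ has fewer than $\beta(\ell)$ multiple cells, and their fibres have total size at most $2\beta(\ell)$.

For a set $K$ of colours, call a cell *$K$-usable* if it is blank, or single with colour outside $K$. By (1), the number $u_K(\ell)$ of $K$-usable cells in $\ell$ satisfies
$$2u_K(\ell)\ \ge\ u_K(\ell)+\beta(\ell)\ \ge\ n-|K|+1.\tag{2}$$

Put $\gamma=10^{-6}$ and $\alpha=10^{-30}$.

## 3. Few missing pairs

**Proposition 3.** *If $n$ is large and at most $\alpha n^2$ cells are blank, then there is a transversal.*

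*Proof.* Call a colour *rich* if it has at least $(1-\gamma)n$ single cells, *poor* if it has fewer than $\gamma n$, and *middling* otherwise. Let there be $s$ poor and $m$ middling colours. By (1), $s+m\le2\alpha n/\gamma$.

In this proof, *usable* means blank, or single with a poor colour. There are at most $3\alpha n^2$ usable cells. By (2), each line contains at least $\delta=(s+2)/2$ of them.

Call a line *heavy* if it has at least $\gamma n$ usable cells. Let there be $x$ heavy rows and $y$ heavy columns, so $x,y\le3\alpha n/\gamma$. By (1), every other line has at least $(1-3\gamma)n$ single cells of rich colours.

Let $E$ be the set of usable cells on no heavy line. Counting along the non-heavy rows or the non-heavy columns gives
$$|E|\ge(\delta-\min(x,y))\,n/2.\tag{3}$$

In both cases below we delete all heavy lines and all non-rich colours, and fewer than $\gamma n/10$ lines and colours in total. The remaining single cells therefore satisfy the degree hypothesis of Theorem 2.

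*Case 1: $x+y\ge s+10$ or $|E|\ge n/1000$.* First choose a partial transversal of $\max(0,s+10-x-y)$ cells of $E$. If this number is positive, then by (3) it is at most $8+4|E|/n\le8004|E|/n$. A greedy choice succeeds, because each chosen cell excludes at most $3\gamma n$ cells of $E$.

Next add greedily one usable cell for each heavy line, with its other line non-heavy. Then add one single cell of each middling colour. The uncovered array has order $N\le n-(s+10)-m$, and all $n-1-s-m\ge N+9$ rich colours are unused. Keep $N+9$ of them and apply Theorem 2(1).

*Case 2: $x+y\le2\delta+7$ and $|E|<n/1000$.* Since $2\delta$ is an integer, (3) gives $x,y\ge\delta$. Hence $x,y\le\delta+7$, and $\delta/x,\delta/y\ge1/8$.

The non-heavy rows have at least $\delta(n-x)-|E|\ge0.99\delta n$ usable cells in heavy columns. So some heavy column $j$ has at least $0.99\delta n/y$ usable cells. Likewise some heavy row $i$ has at least $0.99\delta n/x$. In each of these two lines, all but at most $s$ usable cells are blank.

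Set $i$ and $j$ aside. Cover the other heavy lines and the middling colours as in Case 1. The remaining array has order $N=n+1-x-y-m$, and there are $N+(x+y-2\delta)$ unused rich colours. Let $X_1$ be the set of remaining rows that are blank in column $j$, and $Y_1$ the set of remaining columns that are blank in row $i$. Then
$$|X_1|\ge0.98\,\delta n/y,\qquad |Y_1|\ge0.98\,\delta n/x.$$

If $x+y\ge2\delta+2$, apply Theorem 2(2) with $\sigma=2$. Otherwise $\delta/x+\delta/y\ge4\delta/(2\delta+1)\ge4/3$, and we apply it with $\sigma=-1$. Two blank cells, one in row $i$ and one in column $j$, complete the transversal. ∎

## 4. Many missing pairs force a block structure

Suppose that Theorem 1 fails. By Proposition 3 there is a sequence of instances with $n\to\infty$, each having more than $\alpha n^2$ blank cells and no transversal. Asymptotic notation in Sections 4 and 5 refers to this sequence.

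**Proposition 4.** *There are partitions $A\sqcup X$ of the rows and $B\sqcup Y$ of the columns, and a set $K_0$ of colours, such that:*

- *$n-|K_0|\ge2\alpha n/3$ and $|X|,|Y|=(n-|K_0|)/2+o(n)$;*
- *all but $o(n^2)$ cells of $A\times Y$ and of $X\times B$ are blank;*
- *every colour of $K_0$ has $|A|-o(n)$ single cells in $A\times B$.*

### 4.1 Two lemmas

Let $\nu$ be the largest number of blank cells with no two on a line. By König's theorem, $\nu\ge\alpha n$. The first lemma adapts the argument of [3, 12].

**Lemma 5.** *Some partial transversal has $\nu$ blank cells and at least $n-\sqrt n$ cells in all.*

*Proof.* Among the partial transversals with $\nu$ blank cells, let $M$ have maximum size $n-h$. Let $r_1,\dots,r_h$ be the uncovered rows. Let $J$ be the set of columns of the single cells of $M$, and let $c(j)$ be the colour used in column $j\in J$.

By symmetry, assume that a column $j_0$ maximises $\beta$ among the uncovered lines. If $(i,j_0)$ is blank, then row $i$ contains a blank cell of $M$, by the maximality of $\nu$. Let $G$ consist of the columns of these cells of $M$ together with the uncovered columns. Then $|G|=\beta(j_0)+h$ and $G\cap J=\emptyset$.

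We construct sets $\emptyset=J_0\subseteq\dots\subseteq J_h\subseteq J$ with $|J_l|\ge lh$ and the following property. For each $j\in J_l$, a partial transversal omitting $c(j)$ can be obtained from $M$ by moving some cells in the columns $J_l$, within their columns, to the rows $r_1,\dots,r_l$.

Given $J_l$ with $l<h$, put $K=\{c(j):j\in J\setminus J_l\}$. Let $e$ be a $K$-usable cell in row $r_{l+1}$. Either $M$ or one of the modifications just described omits the colour of $e$, if it has one. Call this partial transversal $M'$.

The cell $e$ is not in a column of $G$. Otherwise we could add it to $M'$, after moving the blank cell of $M'$ in that column, if there is one, along its row to column $j_0$. So by (2), the number of such cells $e$ in the columns $J$ is at least
$$(n-|K|-\beta(r_{l+1}))-(n-|G|-|J|)\ge|J_l|+h.$$
If $e$ is in a column $j\in J\setminus J_l$, then moving the cell of $M'$ in that column to $e$ frees $c(j)$. Adding these columns to $J_l$ gives $J_{l+1}$.

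Finally, $h^2\le|J|\le n$. ∎

Call a directed cycle *long* if it has length at least 3.

**Lemma 6.** *Consider a loopless digraph on at most $q$ vertices.*

*(a) At most $2q$ arcs lie inside a strong component but on no long cycle.*

*(b) If $\sum_v|d^+(v)-d^-(v)|=o(q^2)$, then $o(q^2)$ arcs join different strong components.*

*Proof.* (a) In each strong component take a spanning in-tree and a spanning out-tree with a common root. An arc of the component whose reverse is in neither tree lies on a long cycle.

(b) Let $R^+(v)$ be the set of vertices reachable from $v$, and $R^-(v)$ the set of vertices that reach $v$, both including $v$. Put $\phi(v)=|R^+(v)|-|R^-(v)|$. For an arc $u\to v$,
$$\phi(u)-\phi(v)=|R^+(u)\setminus R^+(v)|+|R^-(v)\setminus R^-(u)|.$$
Let $O_u$ be the set of out-neighbours of $u$ outside its component. For $v,v'\in O_u$, either $v'\in R^+(u)\setminus R^+(v)$ or $v\in R^-(v')\setminus R^-(u)$. Hence
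$$\sum_u|O_u|^2\le\sum_{u\to v}(\phi(u)-\phi(v))=\sum_v\phi(v)(d^+(v)-d^-(v))=o(q^3).$$
Now apply Cauchy–Schwarz. ∎

### 4.2 Trades

Choose a partial transversal $M$ maximising $n^{1/4}|M|+\#\{\text{blank cells of }M\}$. By Lemma 5 it has at least $\nu-n^{3/4}$ blank cells.

Permute the columns so that $M$ lies on the diagonal, and fix an index $i_0$ with $(i_0,i_0)\notin M$. If $(i,i)\in M$ is single, give its colour the name $i$. Give the other colours names outside $[n]$. A *symbol* is an index or the name of a colour.

A *trade* on $I\subseteq[n]$ replaces the cells of $M$ in $I\times I$ by $|I|$ cells of $I\times I$, so that the result is a partial transversal. Its *footprint* is $I$ together with the colours of the new cells. It *frees* every colour absent from the result. Trades with disjoint footprints can be performed together. By the choice of $M$, no trade on fewer than $n^{1/4}$ indices involves $i_0$.

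Put $\Lambda=\lfloor\log n\rfloor$ and $L=\lfloor\log\log n\rfloor$, so that $\Lambda^L=n^{o(1)}$. Let $U_l$ be the set of colours $c$ with the following property: for every set $W\not\ni c$ of at most $\sqrt n/2^l$ symbols, some trade on at most $\Lambda^l$ indices frees $c$ and has footprint disjoint from $W$.

The sets $U_l$ increase with $l$ and contain all colours not used by $M$. Fix $l<L$ with $|U_{l+1}\setminus U_l|\le n/L$. Let $Z\subseteq[n]$ be the set of colours outside $U_l$, and write $n-|Z|=2\rho n$. The indices of the blank cells of $M$ lie outside $Z$, so $\rho\ge\alpha/3$. For each $z\in Z\setminus U_{l+1}$, fix a set $W_z$ witnessing that $z\notin U_{l+1}$.

Let $D$ be the digraph on $[n]$ with an arc $i\to j$ whenever $i\ne j$ and $(i,j)$ is $Z$-usable. An arc has the colour of its cell, if there is one. By (2), all in-degrees and out-degrees are at least $\rho n-1$.

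**Claim A.** *Let $C$ be a directed cycle on at most $\Lambda/2$ indices. Suppose that:*

- *each step $i\to j$ is an arc of $D$, or a single cell whose colour lies in $Z\cap V(C)$;*
- *the colours of the steps are distinct, and those on arcs of $D$ are not vertices of $C$.*

*Then $i_0\notin V(C)$. Moreover, if $z\in(Z\setminus U_{l+1})\cap V(C)$ is not the colour of a step, then $W_z$ contains a vertex or a colour of $C$.*

*Proof.* Let $W$ be a set of at most $\sqrt n/2^{l+1}$ symbols containing no vertex or colour of $C$. Take in turn each colour $c$ on a $D$-arc of $C$. Since $c\in U_l$, it is freed by a trade on at most $\Lambda^l$ indices whose footprint avoids $W$, the earlier footprints, and all symbols of $C$ other than $c$.

Perform these trades, and replace the cells of $M$ on $V(C)$ by the steps of $C$. This is a trade on at most $\Lambda^{l+1}$ indices, including $V(C)$, and its footprint avoids $W$. It frees each $z\in Z\cap V(C)$ that is not the colour of a step. Taking $W=\emptyset$ and $W=W_z$ proves the two assertions. ∎

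### 4.3 Two blocks

Call a path or cycle of $D$ *clean* if its vertices and the colours of its arcs are all distinct symbols. Put $q=\lfloor\sqrt L\rfloor$. For $u\ne v$, write $u\Rightarrow v$ if every set of at most $\sqrt n$ symbols not containing $u$ or $v$ is avoided by some clean path from $u$ to $v$ with at most $q$ vertices. When this fails, fix a witnessing set $W_{uv}$.

**Claim B.** *There is a partition $[n]=S\sqcup Z\sqcup T$ such that:*

1. *$|S|,|T|=\rho n+o(n)$;*
2. *$o(n^2)$ arcs leave $S$, and $o(n^2)$ arcs enter $T$;*
3. *the relation $\Rightarrow$ holds for all but $o(n^2)$ pairs in $Z\times S$ and in $T\times Z$.*

*Proof.* Let $I$ consist of $q$ independent uniformly random vertices. With high probability they are distinct and avoid $\{i_0\}\cup(U_{l+1}\setminus U_l)$.

A colour occurs once in each line, and an off-diagonal cell $(i,j)$ never has colour $i$ or $j$. A union bound, with total error $O(q^4/\sqrt n)$, therefore shows that with high probability:

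- all paths and long cycles in $D[I\cup\{i_0\}]$ are clean;
- every long cycle in $D[I]$ through a vertex $z\in Z$ avoids $W_z$;
- if $u\not\Rightarrow v$, every path of length at least 2 from $u$ to $v$ in $D[I]$ avoids $W_{uv}$.

By Claim A, no long cycle of $D[I\cup\{i_0\}]$ contains $i_0$, and no long cycle of $D[I]$ meets $Z$. Also, a path of length at least 2 from $u$ to $v$ in $D[I]$ implies $u\Rightarrow v$.

Below we use a bounded number of sets of vertices and of pairs, defined from $D$, $Z$, $\Rightarrow$ and at most two members of $I\cup\{i_0\}$. By McDiarmid's inequality and a union bound over those members, we may assume that every such set has the same density in $I$ as in $[n]$, up to $o(1)$. Fix a sample $I$ with all these properties.

Consider a sink or source strong component of $D[I]$. By the degree bounds it has at least $(\rho-o(1))q$ vertices. By Lemma 6(a), only $O(1)$ of them lie in $Z$. Since $|I\setminus Z|=(2\rho+o(1))q$, there are at most two such components.

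Choose distinct $v_1,v_2\in I$ with $i_0\to v_1$ and $v_2\to i_0$. There is no path from $v_1$ to $v_2$ in $D[I]$. So a sink component $S_I$ reachable from $v_1$ differs from a source component $T_I$ that reaches $v_2$. These are thus the only sink or source components, and each has $(\rho+o(1))q$ vertices. Every vertex of $I\setminus(S_I\cup T_I)$ reaches all of $S_I$ and is reached from all of $T_I$. For each such vertex, these paths can be taken to have length at least 2, with at most one exception in each of $S_I$ and $T_I$.

Take $u\in S_I$ and $u'\in T_I$, and put $S=N_D^+(u)$ and $T=N_D^-(u')$. The sets $S\cap I$ and $T\cap I$ differ from $S_I$ and $T_I$ in $o(q)$ vertices. Transferring densities from $I$ to $[n]$ gives 1–3. It also shows that changing $S$ and $T$ by $o(n)$ vertices makes them partition $[n]\setminus Z$. ∎

**Claim C.** *$Z$ spans $o(n^2)$ arcs of $D$.*

*Proof.* Otherwise, along a subsequence, $Z$ spans at least $\eta n^2$ arcs for some fixed $\eta>0$. Choose $z^*\in Z\setminus U_{l+1}$ that has at least $\eta n/2$ in-neighbours in $Z$ and satisfies $z^*\Rightarrow s$ for all but $o(n)$ vertices $s\in S$.

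Define a digraph $\Gamma$ on $Z\cup T$. For $z\in Z$, it has an arc from $z$ to $v$ if colour $z$ occupies a single cell $(s,v)$ with $s\in S$, $z\Rightarrow s$ and $z^*\Rightarrow s$. Write $s=s(z,v)$. This function is injective in each variable, so all in-degrees and out-degrees of $\Gamma$ are at most $|S|$.

By Claim B(2) and (1), the rectangle $S\times(Z\cup T)$ has $o(n^2)$ cells that are $Z$-usable and at most $|S|^2+o(n^2)$ multiple cells. So at least $|S||Z|-o(n^2)$ of its cells are single with colour in $Z$. All but $o(n^2)$ of these give arcs of $\Gamma$. Hence all but $o(n)$ vertices of $Z$ have out-degree $\rho n-o(n)$ in $\Gamma$.

Take a new random sample $I'$ of $q'\le q$ vertices of $[n]$, where $q'\to\infty$ sufficiently slowly. Let $\Gamma'$ be the subgraph of $\Gamma$ that it induces. With high probability:

- in $\Gamma'$, vertices of $Z$ have out-degree at least $(\rho-o(1))q'$, and all in-degrees are at most $(\rho+o(1))q'$;
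- $t\Rightarrow z$ for all $t\in T\cap I'$ and $z\in Z\cap I'$;
- at least $\eta q'/3$ vertices of $Z\cap I'$ are in-neighbours of $z^*$ in $D$;
- the sampled vertices, the symbols $s(z,v)$ for arcs of $\Gamma'$, and the colours of the $D$-arcs from $I'$ to $z^*$ all avoid $W_{z^*}\cup\{z^*\}$, and they are distinct except that possibly $s(z,v)=s(v,z)$.

Let $Z'$ be the set of vertices of $Z\cap I'$ that cannot reach $T$ in $\Gamma'$. No arc of $\Gamma'$ leaves $Z'$, so the degree bounds give $\sum|d^+-d^-|=o(q'^2)$ in $\Gamma'[Z']$. By Lemma 6, all but $o(q')$ vertices of $Z'$ lie on long cycles. So some $z_0\in Z\cap I'$ with $z_0\to z^*$ in $D$ either lies on a long cycle of $\Gamma'$, or starts a path of $\Gamma'$ ending at some $t\in T$.

Expand this cycle or path as follows.

- Replace the arc from $z_0$ to $v$ by the arc $z_0\to z^*$, then a $D$-path from $z^*$ to $s(z_0,v)$, then the cell $(s(z_0,v),v)$, which has colour $z_0$.
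- Replace every other arc, from $z$ to $v$ say, by a $D$-path from $z$ to $s(z,v)$ followed by the cell $(s(z,v),v)$, which has colour $z$.
- In the path case, close up with a $D$-path from $t$ to $z_0$.

By the definition of $\Rightarrow$, we can choose these paths one at a time to be clean and to avoid $W_{z^*}$ and all other symbols of the construction. The resulting cycle has $O(q^2)\le\Lambda/2$ vertices. It contains $z^*$ and has no step of colour $z^*$. This contradicts Claim A. ∎

*Proof of Proposition 4.* Take the row classes $A=S\cup Z$ and $X=T$, and the column classes $B=Z\cup T$ and $Y=S$. For $i\in A$, let $w_i$ be the number of $Z$-usable cells of row $i$ in $B$, and $b_i$ the number of its blank cells in $Y$. Claims B and C give $\sum w_i=o(n^2)$.

By (2), $2\rho n\le|Y|+b_i+2w_i$. So all but $o(n^2)$ cells of $A\times Y$ are blank. The same argument applied to columns handles $X\times B$.

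By (1), row $i$ has at least $|B|-|Y|-2w_i$ single cells in $B$ with colours in $Z$. These total at least $|A||Z|-o(n^2)$, and each colour contributes at most $|A|$. Deleting $o(n)$ colours from $Z$ therefore gives a suitable $K_0$. ∎

## 5. The block structure contains a transversal

We now obtain a contradiction from Proposition 4. Call $A$ and $Y$ *partners*, and likewise $X$ and $B$.

Let $\theta\to0$ so slowly that the $o(n)$ terms in Proposition 4 are at most $\theta n$, and all but $\theta n$ lines have at most $\theta n$ non-blank cells in the partner class. Call the remaining lines *exceptional*. Put $\eta=\sqrt\theta$.

By (2), every line has at least $\alpha n/3$ cells that are $K_0$-usable. So we can reassign the exceptional lines to classes so that each has at least $\eta n$ such cells in its partner class. All four classes have size at least $\alpha n/4$, now and after the $O(\theta n)$ changes below. Put
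$$d=|A|-|Y|=|B|-|X|=|K_0|+O(\theta n).$$
If $d<0$, then $|K_0|=O(\theta n)$. In that case replace $K_0$ by $\emptyset$, interchange $A$ with $X$, and interchange $B$ with $Y$. This changes the sign of $d$, so we may assume $d\ge0$.

Start with $K=K_0$. While $d>|K|$, perform either of the following operations if possible.

- If a row of $A$ or a column of $B$ has at least $\eta n$ cells in $A\times B$ that are $K$-usable, move it to $X$ or $Y$ respectively and declare it exceptional. This lowers $d$ by one.
- If a colour outside $K$ has at least $\eta n$ single cells in $A\times B$, add it to $K$.

The process stops after $O(\theta n)$ steps. Put $t=\max(0,d-|K|)=O(\theta n)$.

We claim that $A\times B$ contains a partial transversal of $t$ cells that are $K$-usable. Suppose $t>0$, and by symmetry that $|X|\ge|Y|$. If a row of $A$ has $w$ such cells in $B$, then by (1) it has fewer than $|Y|+w$ multiple cells. Hence
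$$2w\ge|B|-|Y|-|K|\ge t.$$
So $A\times B$ has at least $t\alpha n/8$ cells that are $K$-usable. As neither operation is possible, choosing one of them excludes at most $3\eta n$. The claim follows greedily.

Extend these $t$ cells by one single cell of $A\times B$ for each colour of $K\setminus K_0$. Then cover each exceptional line not yet covered by a $K$-usable cell of $A\times Y$ or $X\times B$. At every step at least $\eta n-O(\theta n)>0$ choices are available.

No colour of $K_0$ has been used. The uncovered parts $A',B',X',Y'$ of the classes satisfy
$$|A'|-|Y'|=|B'|-|X'|=r,\qquad\text{where } 0\le r=d-t-|K\setminus K_0|\le|K_0|.$$
Each colour of $K_0$ has at least $|A'|-O(\theta n)\ge r+\alpha n/5$ single cells in $A'\times B'$. By (T3), or greedily if $r$ is bounded, we can add $r$ of these cells with distinct colours.

Partner classes now have equally many uncovered lines, at least $\alpha n/5$ each. Every uncovered line has $O(\theta n)$ non-blank cells in its partner class. Hall's theorem completes the transversal with blank cells.

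This contradiction proves Theorem 1, given Theorem 2.

## 6. Proof of Theorem 2

An *element* is a vertex or a colour of $G$, and we regard an edge as a set of three elements. A set of elements is *tileable* if it is a disjoint union of edges. A *pair* is a set $\{x,y\}$ with $x\in X$ and $y\in Y$.

### 6.1 An approximate result

**Lemma 7.** *Suppose a properly edge-coloured bipartite graph has $N$ vertices in each class and $N$ colours, and every element is on at least $0.99N$ edges. If $N$ is large, it has a rainbow matching of size at least $N-N^{3/4}$.*

*Proof.* Let $B$ be the element–edge incidence matrix. Let $L$ be the matrix with $N$ on the diagonal, $1$ between elements of different parts, and $0$ elsewhere. Then $E=L-BB^{\mathsf T}$ is non-negative, with row sums at most $0.03N$.

Both $L$ and $E$ preserve the space of vectors $b$ that have the same sum $\tau(b)$ on each of the three parts. On this space
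$$L^{-1}b=\frac bN-\frac{2\tau(b)}{3N^2}\mathbf 1,$$
so $\|L^{-1}E\|_\infty\le0.05$. Hence $a=\sum_{j\ge0}(L^{-1}E)^j\mathbf 1/(3N)$ satisfies $BB^{\mathsf T}a=\mathbf 1$. The edge weights $w=B^{\mathsf T}a$ lie in $[1/(2N),2/N]$ and sum to 1 at each element.

Keep each edge $e$ independently with probability $Nw_e/2$. With high probability all degrees become $N/2\pm N^{0.6}$. Apply (T1) and take the largest matching. ∎

### 6.2 Switchers

A *track* is a path $xy'x'y$ in $G$ with $x\in X$ and with three distinct colours $c_1,c_2,c_3$ in this order. Its *word* is $(c_1,c_2,c_3)$ and its *end pair* is $\{x,y\}$. Different tracks with the same word have disjoint end pairs.

A *switcher* for disjoint pairs $e,f$ is a set $Q$, disjoint from both, such that $Q\cup e$ and $Q\cup f$ are tileable. Two vertex-disjoint tracks with the same word give a switcher for their end pairs, namely the three colours and the four inner vertices. Indeed, we can use the outer edges of either track and the middle edge of the other.

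**Lemma 8.** *All but $o(N^4)$ tracks can be called* good *so that the following holds. If $e,f$ are the end pairs of two different good tracks with the same word, and $W$ is any set of at most $N^{0.999}$ elements, then $e,f$ have a switcher of size $O(\log^2N)$ that avoids $W$.*

*Proof.* Form a bipartite graph whose nodes are the pairs and the words, in which each track joins its end pair to its word. Pairs have degree at least $N^2/2$, and words have degree at least $N/2$. Let $V_0,V_1,\dots$ be the stationary simple random walk on this graph.

A step *introduces* those of the seven elements of its track that are not in the node it leaves. Since the colouring is proper,
$$\text{from any node, the next step introduces a given element with probability at most }6/N.\tag{4}$$

*Choosing the length.* Let $h_t=H(V_t\mid V_0)\le4\log N$, where $H$ is entropy. By the Markov property, $h_t-h_{t-j}$ equals the mutual information $I(V_1,\dots,V_j;V_t\mid V_0)$. So $h_t$ is non-decreasing. Its increments are non-increasing, by data processing.

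By pigeonhole, some power of two $k\in[\log N,\log^2N]$ satisfies $h_{2k}-h_k=o(\log N)$. Then
$$h_{2k+1}-h_{2k}\le(h_{2k}-h_k)/k=o(1).$$
Let $\mu_v$ and $\mu_v^+$ be the laws of $V_{2k}$ and $V_{2k+1}$ given $V_0=v$. The last bound says that the expected relative entropy of $\mu_{V_1}$ with respect to $\mu^+_{V_0}$ is $o(1)$. By Pinsker's inequality, for all but $o(N^4)$ tracks, the end pair $e$ and the word $w$ satisfy
$$d_{\rm TV}(\mu_e,\mu_w^+)\le0.1.\tag{5}$$

*Light walks.* Let $J(u,v)$ be the set of elements that occur in the first $2k$ tracks with probability at least $N^{-1/2}$, conditional on $V_0=u$ and $V_{2k}=v$. Take it to be empty if this event is impossible. Then $|J(u,v)|\le14k\sqrt N$, and $J(u,v)=J(v,u)$ by reversibility.

The *interior* of a walk is the set of its elements outside its two end nodes. Call a walk of length $2k$ *light* if its interior avoids $J(V_0,V_{2k})$.

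Let $\mathcal E$ be the event that one of the first $k$ steps introduces an element of $J(V_0,V_{2k})$. Let $\mathbb Q$ be the law obtained by resampling $V_{2k}$ from $\mu_{V_0}$, conditionally independently of $V_1,\dots,V_k$. By (4), $\mathbb Q(\mathcal E)\le N^{-1/3}$. The true law of $(V_0,\dots,V_k,V_{2k})$ has relative entropy $h_{2k}-h_k$ with respect to $\mathbb Q$. So data processing gives
$$\mathbb P(\mathcal E)\le\frac{h_{2k}-h_k+\log2}{\tfrac13\log N}=o(1).$$
The same holds for the reversed walk. Hence the walk is light with probability $1-o(1)$.

Call a track *good* if it satisfies (5) and the walk started at its end pair is light with probability at least $0.99$. All but $o(N^4)$ tracks are good.

*Building the switcher.* Let $e,f,W$ be as in the statement. By (5), $d_{\rm TV}(\mu_e,\mu_f)\le0.2$. Call a walk of length $2k$ from $e$ or $f$ *fine* if it is light, introduces no element twice, and introduces no element of $W\cup e\cup f$. By (4), the walk from either start is fine with probability at least $0.98$.

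For either start, the set of endpoints given which the walk is fine with probability at least $1/2$ has measure at least $0.96$. So some endpoint $g$ has this property for both starts.

Fix a fine walk from $e$ to $g$. A random walk from $f$, conditioned to end at $g$, is light and meets the interior of the first walk with probability at most $14kN^{-1/2}<1/2$. So there is a fine walk from $f$ to $g$ whose interior is disjoint from that of the first.

Joining the two walks gives pairs $e=g_0,g_1,\dots,g_{2k}=f$ and switchers $Q_i$ for $g_{i-1},g_i$. All these sets are pairwise disjoint. The union of the $Q_i$ and of $g_1,\dots,g_{2k-1}$ is the required switcher. ∎

**Lemma 9.** *There is a set $P$ of at least $(1-2\varepsilon)N$ disjoint pairs with the following property. Let $e_1,\dots,e_r\in P$ be distinct, with $1\le r\le100$, and let $|W|\le N^{0.998}$. Then there is a set $Q$ of at most $\log^3N$ elements, disjoint from $W$ and from all the $e_i$, such that $Q\cup e_i$ is tileable for every $i$.*

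*Proof.* Only $o(N^2)$ edges are the middle edge of more than $N^2/1000$ tracks that are not good. Choose a colour $c_0$ having $o(N)$ such edges. Let $P$ consist of the vertex pairs of its other edges.

Write $e_i=\{x_i,y_i\}$. For at least $0.97N^2$ choices of colours $(c,c')$, every $e_i$ is the middle of a track $u_iy_ix_iv_i$ with word $(c,c_0,c')$. For at most $0.1N^2$ choices, one of these tracks is not good. For $o(N^2)$ choices, one of $c,c',u_i,v_i$ lies in $W\cup e_1\cup\dots\cup e_r$. Fix a choice with neither defect, and put $f_i=\{u_i,v_i\}$.

By Lemma 8, choose switchers $Q_i$ for $f_i,f_{i+1}$, for $i<r$, disjoint from one another, from $W$ and from all the elements named so far. Put
$$Q=\{c,c'\}\cup\bigcup_i f_i\cup\bigcup_{i<r}Q_i.$$
To tile $Q\cup e_j$, cover $\{c,c'\}\cup e_j\cup f_j$ by the two outer edges of the $j$th track. Then tile $Q_i\cup f_i$ for $i<j$, and $Q_i\cup f_{i+1}$ for $i\ge j$. ∎

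### 6.3 Links and chains

From now on all pairs belong to $P$. Write $x(e)$ and $y(e)$ for the vertices of a pair $e$.

A *link* for $x\in X$ and $y\in Y$ consists of two pairs $e,f$ avoiding $x,y$, and three distinct colours, carried by edges $xy(e)$, $x(e)y(f)$ and $x(f)y$. A link together with $x,y$ is tileable. Choosing $e$ and then $f$ greedily gives:

**(G1)** Any $x,y$ have $\Omega(N)$ disjoint links.

For a set $T$ of colours, a *$T$-chain* is a set of $|T|+1$ pairs whose union with $T$ is tileable after deleting one vertex of $X$ and one of $Y$. These two vertices are its *ends*.

**(G2)** If $|T|\le10$, $X'\subseteq X$, $Y'\subseteq Y$ and $|X'|+|Y'|\ge1.1N$, then there are $\Omega(N)$ disjoint $T$-chains with ends in $X'$ and $Y'$.

To prove this, draw an arc $e\to f$ of colour $c$ when $x(e)y(f)$ has colour $c$. Each colour defines a partial injection on $P$, undefined at no more than $5\varepsilon N$ pairs. Order $T$, and consider the walks $e_0\to\dots\to e_{|T|}$ with this colour sequence. There are at least $(1-52\varepsilon)N$ of them, and each pair lies on at most 11. At least $N/20$ of them have $y(e_0)\in Y'$ and $x(e_{|T|})\in X'$.

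If half of these walks are paths, we are done; this always happens when $T=\emptyset$. Otherwise some non-empty interval $T'$ of the colour sequence traces a directed cycle in $\Omega(N)$ of the walks. This gives $\Omega(N)$ disjoint cycles, each tileable together with $T'$. Combine them greedily with $(T\setminus T')$-chains, which exist by induction. This proves (G2).

**(G3)** If $|T|\le9$ and $|X_1|,|Y_1|\ge N/10$, there are $\Omega(N)$ disjoint sets, each consisting of a colour $z\notin T$ and a $(T\cup\{z\})$-chain with ends in $X_1$ and $Y_1$.

Indeed, (G2) gives $T$-chains with ends in $X$ and $Y_1$. Extend them greedily, joining the $X$-end of each to $y(e)$ for a new pair $e$ with $x(e)\in X_1$.

### 6.4 Completing the proof

*Reservoirs.* Put $p=N^{-0.01}$. Choose $P'\subseteq P$ by keeping each pair with probability $p$. Choose a set $C'$ of colours by keeping each with probability $p/10$. All choices are independent.

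We use the families in (G1) and those in (G2) with $(X',Y')=(X,Y)$. We also use (G2) with $(X_1,Y_1)$ if $\sigma=-1$, and (G3) if $\sigma=2$. There are polynomially many families, and each member consists of at most 12 pairs and colours. By Chernoff's bound we can fix $P'$ and $C'$ so that every family has at least $N^{0.85}$ members using only $P'$ and $C'$, and
$$h:=|P'|=(1+o(1))pN,\qquad 4|C'|\le h.$$

*Packets.* For each $z\in C'$ choose a $\{z\}$-chain and a link for its ends. With $z$ they form a tileable *packet* of four pairs and four colours. Choose the packets greedily to be disjoint, to avoid $P'$, and to contain just one colour of $C'$ each.

*Absorber.* Choose disjoint sets $F,F_0\subseteq P$ of size $2h$, where $F$ contains $P'$ and all pairs in packets. Take the graph given by (T2). For each $i\in[3h]$, apply Lemma 9 to the neighbours of $i$ to obtain a set $Q_i$. Since $h\log^3N=o(N^{0.998})$, these sets can be chosen disjoint from one another, from the pairs in $F\cup F_0$, and from the packets.

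Let $\mathcal A$ be the union of the $Q_i$ and the pairs in $F_0$. By (T2),
$$\mathcal A\text{ together with any }h\text{ pairs of }F\text{ is tileable.}\tag{6}$$

*Covering almost everything.* The union of $\mathcal A$, $P'$ and the packets is tileable and has size $o(N)$. Remove it. Set aside at most nine further elements to equalise the three parts, and apply Lemma 7 to the rest.

Call the elements set aside or left uncovered *loose*. There are $O(N^{3/4})$ of them, with equally many in $X$ and in $Y$. We also keep a *pool* of pairs, initially $P'$. To *open* a packet is to add its pairs to the pool and make its colours loose. We use two moves.

- **Link move.** Given loose $x\in X$ and $y\in Y$, take a link whose pairs lie in $P'$ and are still in the pool, and whose colours lie in $C'$ and in unopened packets. Open these three packets, and tile the link with $x,y$. This removes $x,y$ and creates nine loose colours.
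- **Chain move.** Given a set $T$ of at most ten loose colours, take a $T$-chain from the pool and tile it with $T$. This removes $T$ and makes the two ends loose.

Apply link moves until no vertex is loose. Then, while at least ten colours are loose, apply a chain move to ten of them and a link move to the resulting ends. Each such round lowers the number of loose colours by one.

There are $O(N^{3/4})$ moves in all, and each uses a bounded number of pairs and packets. So one of the $N^{0.85}$ disjoint choices is always available. We end with no loose vertices and a set $T$ of at most nine loose colours.

*The last step.*

- If $\sigma=9$, apply a chain move to $T$ and then a link move. Exactly nine colours, and no vertices, are now loose.
- If $\sigma=2$, use (G3) with $z\in C'$ and pairs from the pool, opening the packet of $z$. The loose elements are now three colours, one vertex of $X_1$ and one of $Y_1$.
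- If $\sigma=-1$, apply a chain move to $T$ with ends in $X_1$ and $Y_1$. These ends are the only loose elements.

In each case, the number of loose colours minus the number of loose $X$-vertices is $\sigma$, as it is for all the elements of $G$. The tiled elements and the unopened packets have as many colours as $X$-vertices. So the same is true of $\mathcal A$ together with the pool.

By (6), $\mathcal A$ has $h$ more colours than $X$-vertices. The pool therefore consists of exactly $h$ pairs of $F$. Tile $\mathcal A$ and the pool by (6), and tile the unopened packets. The resulting rainbow matching covers every vertex that is not loose. This proves Theorem 2, and with it Theorem 1. ∎
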